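\documentclass{amsart}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Definition}[Theorem]{Definition}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\C}{\mathbf C}
\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}

\begin{document}

\title[Volume preserving maps and mutations]{Volume preserving birational maps of tori which are not products of mutations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

Suppose that $T$ is the complex algebraic torus of dimension $n$, with function field $L=\C(x_1,\ldots,x_n)$ and invariant volume form
$$
\omega=d\log x_1\wedge\cdots\wedge d\log x_n.
$$
We regard birational self maps of $T$ as $\C$-automorphisms of $L$. Let $G_n$ be the group of those which fix $\omega$. An element $g\in G_n$ is a {\bf mutation} if there are a basis $\xi_1,\ldots,\xi_n$ of the group of Laurent monomials and a nonzero $h\in\C(\xi_1,\ldots,\xi_{n-1})$ such that
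$$
g(\xi_i)=\xi_i\ \text{ for }i<n,\qquad g(\xi_n)=h\xi_n.
$$
Mutations glue the charts of cluster varieties \cite{GHK}, and they relate the Laurent polynomials which occur as mirrors of Fano varieties \cite{ACGK}. The subgroup $M_n$ which they generate contains the translations of $T$ and $SL_n(\Z)$. The generation problem is to decide if $M_n=G_n$.

When $n=2$ the answer is yes, by Blanc's proof \cite{B} of a conjecture of Usnich \cite{U}. In all dimensions, Corti and Kaloghiros \cite{CK} factor volume preserving maps into volume preserving Sarkisov links, but the intermediate varieties need not be toric.

Loginov and Zhang \cite{LZ} have shown that $G_n$ is not generated by pseudo-regularizable maps if $n\ge4$, and they obtain the same conclusion for $n\ge 3$ over number fields. Their proof uses motivic invariants, as introduced by Lin and Shinder \cite{LS}. A mutation is an automorphism of an open subset of $T$, so it has trivial motivic invariant, and their work gives $M_n\ne G_n$ for $n\ge 4$. The invariant of Lin and Shinder vanishes on all birational self maps of $\mathbf P^3_{\C}$ \cite{LS}. To our knowledge, the problem has remained open for the complex torus of dimension three.

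We solve the problem in this remaining dimension. For all $n\ge 3$, we also show that generation fails for subtraction free maps. Let $S_{\R}\subset L$ be the set of quotients of nonzero polynomials with nonnegative real coefficients. Define $S_{\Z}$ in the same way with integer coefficients, so that $S_{\Z}$ is the universal semifield on $x_1,\ldots,x_n$. An automorphism $g$ with $g(S_{\R})=S_{\R}$ has a tropicalization, which is a piecewise linear bijection of $\R^n$, and $g$ is called a geometric lifting of this bijection. Let $G_n^+\subset G_n$ be the group of volume preserving geometric liftings of the identity.

\begin{Theorem}\label{TheoremA}
Suppose that $n\ge3$. Then there exists a homomorphism $\rho$ from $G_n$ to a free group such that
\begin{enumerate}
\item[1.] $\rho(g)=1$ for every mutation $g$.
\item[2.] $\rho(G_n)$ and $\rho(G_n^+)$ are free of rank $2^{\aleph_0}$.
\item[3.] The image of $\{g\in G_n^+\mid g(S_{\Z})=S_{\Z}\}$ is free of infinite rank.
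\end{enumerate}
\end{Theorem}

Combining this with Blanc's theorem, we have a complete answer to the generation problem.

\begin{Corollary}\label{CorB}
$M_n=G_n$ if and only if $n\le2$. If $n\ge3$, then $G_n$ is not generated by the conjugates of mutations, the elements of finite order and fewer than $2^{\aleph_0}$ further elements. Every group of cardinality at most $2^{\aleph_0}$ is then a quotient of $G_n$ in which all mutations are trivial.
\end{Corollary}

\begin{Corollary}\label{CorC}
Suppose that $n\ge3$. Then the semifield $S_{\Z}$ has automorphisms which tropicalize to the identity and are not products of mutations and monomial automorphisms, even if the mutations are allowed complex coefficients.
\end{Corollary}

The difference between $M_n$ and $G_n$ can also be seen on Laurent polynomials.

\begin{Corollary}\label{CorD}
Suppose that $n\ge3$. Then there exist Laurent polynomials $W_1,W_2$ and $g\in G_n^+$ such that $g(W_1)=W_2$, and no product of mutations and monomial automorphisms takes $W_1$ to $W_2$.
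\end{Corollary}

We make no claim about the special Laurent polynomials which are mirror to Fano varieties. We also do not treat the variant of the generation problem in which a nondegenerate 2-form is to be preserved.

Our method comes from the work of Blanc, Lamy and Zimmermann \cite{BLZ}. They map the whole Cremona group of rank $n\ge 3$ to a free product of sums of copies of $\Z/2$, by counting certain links between conic bundles modulo two. We show that a volume form orients some of these links, so that they can be counted in $\Z$. Free quotients of the whole Cremona group were constructed for $n\ge4$ by Blanc, Schneider and Yasinsky \cite{BSY}, from Severi--Brauer surfaces. That construction does not apply in dimension three.

\section{An outline of the proof}

A mutation is a translation in a split one dimensional torus over a subfield $K$ of $L$. We consider subfields $K$ for which $L$ is the function field of a torsor under a nonsplit torus, and $\omega$ induces its invariant form. We call these subfields twisted (Definition \ref{DefTw}). After a quadratic extension $K'$ of $K$, the field $L$ becomes $K'(z)$, and $\omega=\eta\wedge d\log z$.

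\vskip .1truein
\noindent{\bf Step 1.} (Section \ref{SecTw}) Suppose that $X$ is a Mori conic bundle whose base has function field $K$. Over a non uniruled divisor of the base there is a single divisor of $X$. We record the order of $z$ along it. The change in this order between two conic bundles is an integer, which is additive and is invariant under $G_n$.

\vskip .1truein
\noindent{\bf Step 2.} (Theorem \ref{TheoremHom}) We keep only divisors of large covering gonality. The description in \cite{BLZ} of the relations between Sarkisov links then shows that these integers define a homomorphism to a free group, with one generator for each chosen orbit of twisted subfields. Mutations are in its kernel.

\vskip .1truein
\noindent{\bf Step 3.} (Sections \ref{SecMut} and \ref{SecEx}) The conics
$$
x^2-Hxy+y^2+P(t)=0
$$
give $2^{\aleph_0}$ orbits of twisted subfields. On each we construct a subtraction free translation $z\mapsto (f/\overline f)z$. The divisors $f=0$ and $\overline f=0$ contribute with opposite signs, so we must show that no element of $G_n$ identifies them. They are exchanged by the Galois involution of $K'$, but this involution changes the sign of $\eta$. Lemma \ref{LemmaRigid} shows that there is no other way to exchange them.

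\vskip .1truein
Theorem \ref{TheoremA} and its corollaries are proven in Section \ref{SecFinal}.

\section{Notation}

From now on $n\ge 3$, and $G=G_n$. All varieties, fields and isomorphisms are over $\C$.

The covering gonality of a variety is the least integer $c$ such that a general point lies on an irreducible curve whose normalization has gonality at most $c$. It is a birational invariant, and is equal to 1 exactly for uniruled varieties. We apply these terms to function fields as well.

A divisorial valuation of a function field is a valuation $v=\ord_E$, where $E$ is a prime divisor on a normal projective model. Its residue field is $\kappa(v)$. We say that $v$ is uniruled if $\kappa(v)$ is. If $\beta$ is a rational differential form of top degree, then $v(\beta)$ is its order along $E$.

For $F\in S_{\R}$, let $F^{\rm trop}:\R^n\rightarrow\R$ be the function
$$
F^{\rm trop}(a)=\lim_{\lambda\rightarrow\infty}\lambda^{-1}\log F(\exp(\lambda a_1),\ldots,\exp(\lambda a_n)).
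$$
This operation takes sums to maxima, products to sums and positive constants to zero. If $g(S_{\R})=S_{\R}$, then $g^{\rm trop}=(g(x_1)^{\rm trop},\ldots,g(x_n)^{\rm trop})$. We have $g(F)^{\rm trop}=F^{\rm trop}\circ g^{\rm trop}$, so that $G_n^+$ is a group.

We will make repeated use of two facts on valuations.

\begin{Lemma}\label{LemmaVis}
Suppose that $B$ is a projective variety with Kawamata log terminal singularities, and $v$ is a divisorial valuation of $\C(B)$ which is not uniruled. Then the center of $v$ on $B$ is a divisor.
\end{Lemma}

\begin{proof}
Let $\tilde B\rightarrow B$ be a resolution on which $v=\ord_E$. Its fibers are rationally chain connected \cite{HM1}. If $E$ is exceptional, then a general point of $E$ lies on a contracted rational curve. This curve is in the exceptional locus, and hence is in $E$. Thus $E$ is uniruled.
\end{proof}

\begin{Lemma}\label{LemmaAdj}
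Suppose that $Y$ is a nonsingular projective variety and $D$ is a nonsingular prime divisor on $Y$. Then an automorphism of $\C(Y)$ which fixes $\ord_D$ preserves the space $H^0(Y,K_Y+D)$ of rational top forms.
\end{Lemma}

\begin{proof}
It suffices to show that this space consists of the forms $\beta$ such that $\ord_D(\beta)\ge-1$ and $v(\beta)\ge0$ for all other divisorial valuations $v$. Such forms certainly lie in $H^0(Y,K_Y+D)$.

Conversely, suppose that $\beta\in H^0(Y,K_Y+D)$ and that the center of $v$ has codimension at least two. At the generic point of the center choose uniformizing parameters $u_1,\ldots,u_N$ such that $u_1,u_2$ vanish on the center and $D$ is locally contained in $u_1=0$. Then
$$
\beta=c\,u_2\cdots u_N\,d\log u_1\wedge\cdots\wedge d\log u_N
$$
with $c$ regular. The wedge product has order at least $-1$ at $v$, and $v(u_2)\ge1$. Thus $v(\beta)\ge0$.
\end{proof}

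\section{Mori models and links}

A {\bf Mori model} is a Mori fiber space $X\rightarrow B$, with $X$ projective, $\mathbf Q$-factorial and terminal, together with an identification $\C(X)=L$. Models are taken up to isomorphisms which respect these data. We denote the model by $X$, and write $K(X)=\C(B)\subset L$. The model is a {\bf conic bundle} if $\dim B=n-1$.

An automorphism $g$ of $L$ acts on models by changing the identification. We have $K(gX)=g(K(X))$, and the valuations of the prime divisors of $gX$ are the $\ord_E\circ g^{-1}$ for $E\subset X$.

A pair $(X_1,X_2)$ of models is a {\bf link} if the induced birational map is a Sarkisov link. A link of type I contracts no divisor, the inverse of a link of type III contracts no divisor, and a link of type IV is an isomorphism in codimension one. In a link of type II the two models have the same base $B$, and the link and its inverse each contract one divisor. If the models are conic bundles, these two divisors dominate the same prime divisor of $B$, which is called the {\bf marking} of the link (Section 3 of \cite{BLZ}).

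An {\bf elementary relation} is the closed chain of links dominated by a rank 3 fibration $Z\rightarrow B_0$ (Section 4 of \cite{BLZ}). Of its definition we only need that $\C(B_0)$ is algebraically closed in $L$ and is contained in $K(X)$ for each model $X$ of the chain. In particular, if $\dim B_0=n-1$, then all of these models are conic bundles with $K(X)=\C(B_0)$.

The following theorem collects the results of Blanc, Lamy and Zimmermann which we require. They build on the Sarkisov program of Hacon and McKernan \cite{HM2}, on work of Kaloghiros \cite{K}, and on Birkar's boundedness theorem.

\begin{Theorem}[\cite{BLZ}]\label{TheoremBLZ}
There exists an integer $d\ge1$, depending only on $n$, such that the following hold.
\begin{enumerate}
\item[1.] Any two Mori models are joined by a chain of links. Every closed chain can be made trivial by inserting and deleting elementary relations, and links followed by their inverses.
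\item[2.] If a link of type II between conic bundles occurs in an elementary relation with $\dim B_0\le n-2$, then its marking has covering gonality at most $d$.
\item[3.] Suppose that $X_1\rightarrow B$ and $X_2\rightarrow B$ are conic bundles, and the induced birational map is a map over $B$. Then they are joined by a chain of links in which every model $X$ is a conic bundle with $K(X)=\C(B)$.
\end{enumerate}
\end{Theorem}

Statement 1 is the presentation of the groupoid of birational maps between Mori fiber spaces (Theorem 4.28 of \cite{BLZ}), written for models of a fixed field. Statement 2 is Proposition 5.3 of \cite{BLZ}. The bound given there also involves the connecting gonality of $Z$, which is 1 since $Z$ is rational. Statement 3 is Lemma 3.26 of \cite{BLZ}. We fix $d$ for the rest of the paper.

Suppose that $L$ is the function field of a nonsingular conic over a subfield $K$. Then there is a conic bundle $X$ with $K(X)=K$. To obtain it, realize $K\subset L$ by a morphism of nonsingular projective varieties and run a relative minimal model program. It ends with a Mori fiber space \cite{BCHM}. The function field of its base contains $K$ and is algebraic over $K$, so it is $K$.

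\begin{Lemma}\label{LemmaDiv}
Suppose that $\pi:X\rightarrow B$ is a conic bundle, $K=K(X)$, and $v$ is a divisorial valuation of $K$ which is not uniruled. Then there is exactly one prime divisor $E$ on $X$ such that the restriction of $\ord_E$ to $K$ is a positive multiple of $v$. This restriction is equal to $v$.
\end{Lemma}

\begin{proof}
The base of a Mori model has Kawamata log terminal singularities \cite{F}. By Lemma \ref{LemmaVis}, $v=\ord_\Gamma$ for a prime divisor $\Gamma$ on $B$. The divisors in question are those which dominate $\Gamma$. Let $E$ be one of them, and let $b$ be a general point of $\Gamma$. The fiber $\pi^{-1}(b)$ is a connected curve.

If a second divisor dominates $\Gamma$, then $\pi^{-1}(b)\not\subset E$, so some component of this fiber has positive intersection number with $E$. But $E$ is disjoint from a general fiber of $\pi$, and the relative Picard number is one. Thus $E$ has degree zero on every contracted curve. This proves uniqueness.

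Since $X$ is terminal, its singular locus has dimension at most $n-3$, and so does not meet $\pi^{-1}(b)$. Near this fiber $E$ is Cartier, and $\pi^*\Gamma=kE$ for some $k\ge 1$. Take a general curve in $B$ through $b$ which is transversal to $\Gamma$ there. By Tsen's theorem, $\pi$ has a section over its normalization. A local equation of $\Gamma$ vanishes to order one on this section at $b$, so $k=1$.
\end{proof}

We denote the valuation $\ord_E$ of Lemma \ref{LemmaDiv} by $\nu_{X,v}$.

\section{Twisted subfields}\label{SecTw}

Suppose that $L$ is the function field of a nonsingular conic $C$ over a subfield $K$. Since $\Omega^n_{L}=\Omega^{n-1}_K\otimes_K\Omega^1_{L/K}$, the form $\omega$ determines a rational 1-form $\alpha$ on $C$, up to a factor in $K^*$.

\begin{Definition}\label{DefTw}
$K$ is {\bf twisted} if $\dv(\alpha)=-p$, where $p$ is a closed point of $C$ of degree two.
\end{Definition}

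Suppose that $K$ is twisted. Let $K'$ be the residue field of $p$, let $L'=L\otimes_KK'$, and let $\iota$ be the involution of $L'$ over $L$. Over $K'$, the point $p$ splits into the tautological point $p_0\in C(K')$ and its conjugate $p_\infty$. Choose $z\in L'$ with divisor $p_0-p_\infty$. It is unique up to a factor in $(K')^*$, and $L'=K'(z)$. We have
\begin{equation}\label{eq1}
\omega=\eta\wedge d\log z
\end{equation}
for a unique $\eta\in\Omega^{n-1}_{K'}$, which is independent of the choice of $z$. Since $z\,\iota(z)\in K'$ and $\iota(\omega)=\omega$, we have
\begin{equation}\label{eq2}
\iota(\eta)=-\eta.
\end{equation}

These constructions depend only on $K\subset L$ and $\omega$. Thus if $g\in G$, then $g(K)$ is twisted, and $g$ induces an isomorphism $g':K'\rightarrow g(K)'$ which takes the form $\eta$ of $K$ to that of $g(K)$. The isomorphism $g\otimes g'$, which we also denote by $g$, takes a choice of $z$ for $K$ to a choice of $z$ for $g(K)$.

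In particular, suppose that $g\in G$ is the identity on $K$. Then $g'$ is either the identity or $\iota$, and (\ref{eq2}) excludes $\iota$. Thus
\begin{equation}\label{eq3}
g\text{ is the identity on }K',\quad\text{and}\quad g(z)=uz\text{ for some }u\in (K')^*.
\end{equation}

\begin{Definition}
A {\bf mark} of a twisted subfield $K$ is a divisorial valuation $w$ of $K'$ such that $w\circ\iota\ne w$ and $\kappa(w)$ has covering gonality greater than $d$.
\end{Definition}

An element $g\in G$ takes a mark $w$ of $K$ to the mark $w\circ(g')^{-1}$ of $g(K)$.

Suppose that $w$ is a mark, and let $v$ be its restriction to $K$. Since $v$ splits in $K'$, it has value group $\Z$ and $\kappa(v)=\kappa(w)$. In particular, $v$ is not uniruled.

Let $X$ be a conic bundle with $K(X)=K$. An extension of $\nu_{X,v}$ to $L'$ restricts on $K'$ to $w$ or to $w\circ\iota$, and composition with $\iota$ exchanges the two cases. Since $[L':L]=2$, there are exactly two extensions, and they have value group $\Z$. Let $\nu_{X,w}$ be the one which restricts to $w$.

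For conic bundles $X_1,X_2$ with $K(X_1)=K(X_2)=K$, define
$$
\delta_w(X_1,X_2)=\nu_{X_1,w}(z)-\nu_{X_2,w}(z)\in\Z.
$$
Both valuations restrict to $w$ on $K'$, so this number is independent of the choice of $z$.

\begin{Lemma}\label{LemmaDelta}
Suppose that $X_1,X_2,X_3$ are conic bundles with $K(X_i)=K$, where $K$ is twisted.
\begin{enumerate}
\item[1.] $\delta_w(X_1,X_2)+\delta_w(X_2,X_3)=\delta_w(X_1,X_3)$ for every mark $w$.
\item[2.] $\delta_w(X_1,X_2)=0$ for all but finitely many marks $w$.
\item[3.] If $(X_1,X_2)$ is a link and $\delta_w(X_1,X_2)\ne0$ for some mark $w$, then the link is of type II, and its marking has covering gonality greater than $d$.
\end{enumerate}
\end{Lemma}

\begin{proof}
1 is immediate. Suppose that $\delta_w(X_1,X_2)\ne0$, and let $v$ be the restriction of $w$ to $K$. Then $\nu_{X_1,v}\ne\nu_{X_2,v}$. By the uniqueness in Lemma \ref{LemmaDiv}, the divisor of $X_1$ which defines $\nu_{X_1,v}$ is contracted on $X_2$, and the divisor of $X_2$ which defines $\nu_{X_2,v}$ is contracted on $X_1$.

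A birational map contracts only finitely many divisors, and 2 follows. If $(X_1,X_2)$ is a link, then it and its inverse both contract a divisor, so it has type II. Its marking is the center of $v$ on the base, which has function field $\kappa(w)$. This proves 3.
\end{proof}

\section{Construction of the homomorphism}

Suppose that $\{K_j\}_{j\in J}$ are twisted subfields which lie in distinct $G$-orbits, and that $w_j$ is a mark of $K_j$ for each $j$. If $K$ is in the orbit of $K_j$, let $\mathcal W(K)$ be the set of marks $w$ of $K$ such that some element of $G$ takes $(K_j,w_j)$ to $(K,w)$. Let $\mathcal F$ be the free group on symbols $\{a_j\}_{j\in J}$.

\begin{Theorem}\label{TheoremHom}
There exists a homomorphism $\rho:G\rightarrow \mathcal F$ such that
\begin{enumerate}
\item[1.] $\rho(g)=1$ for every mutation $g$.
\item[2.] If $g\in G$ is the identity on $K_j$, and $g(z)=uz$ as in (\ref{eq3}), then $\rho(g)$ is conjugate to $a_j^k$, where
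$$
k=\sum_{w\in \mathcal W(K_j)}w(u).
$$
\end{enumerate}
\end{Theorem}

\begin{proof}
Suppose that $X_1,X_2$ are conic bundles such that $K(X_1)=K(X_2)=K$ is in the orbit of some $K_j$. Set
$$
\delta(X_1,X_2)=\sum_{w\in \mathcal W(K)}\delta_w(X_1,X_2).
$$
This sum is finite and is additive, by Lemma \ref{LemmaDelta}. If such a pair is a link, define $c(X_1,X_2)=a_j^{\delta(X_1,X_2)}$. The index $j$ is determined by $K$, since the orbits are distinct. For all other links define $c(X_1,X_2)=1$.

We have $c(X_2,X_1)=c(X_1,X_2)^{-1}$. The constructions of Section \ref{SecTw} commute with $G$, and $g\in G$ takes $\mathcal W(K)$ onto $\mathcal W(g(K))$. Thus
\begin{equation}\label{eq4}
c(gX_1,gX_2)=c(X_1,X_2)\quad\text{for }g\in G.
\end{equation}

We will show that the product of the values of $c$ along an elementary relation is 1. If $\dim B_0\le n-2$, then every factor is 1, by 3 of Lemma \ref{LemmaDelta} and 2 of Theorem \ref{TheoremBLZ}. If $\dim B_0=n-1$, then all models of the relation are conic bundles with the same field $K$. When $K$ is in none of the chosen orbits, every factor is 1. When $K$ is in the orbit of $K_j$, the factors are powers of $a_j$, and their exponents sum to zero by additivity.

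By 1 of Theorem \ref{TheoremBLZ}, the product of the values of $c$ along a chain depends only on its two ends. We thus extend $c$ to all pairs of Mori models, so that (\ref{eq4}) holds and $c(X_1,X_2)c(X_2,X_3)=c(X_1,X_3)$. Fix a model $X_0$, and define $\rho(g)=c(X_0,gX_0)$. Then
$$
\rho(gh)=c(X_0,gX_0)\,c(gX_0,ghX_0)=\rho(g)\rho(h).
$$
For any model $X$ we have
\begin{equation}\label{eq5}
\rho(g)=c(X_0,X)\,c(X,gX)\,c(X_0,X)^{-1}.
\end{equation}

Now suppose that $g\in G$ is the identity on a subfield $K$ over which $L$ is the function field of a nonsingular conic. Choose a conic bundle $X$ with $K(X)=K$. The models $X$ and $gX$ have the same base. By 3 of Theorem \ref{TheoremBLZ}, they are joined by a chain of conic bundles which all have the field $K$.

If $g$ is a mutation, take $K=\C(\xi_1,\ldots,\xi_{n-1})$. The form $\alpha=d\log\xi_n$ has its poles at two $K$-rational points, so $K$ is not twisted. Every link of the chain has $c=1$, and 1 follows from (\ref{eq5}).

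If $K=K_j$, additivity gives $c(X,gX)=a_j^{\delta(X,gX)}$. Since $g$ is the identity on $K_j'$, we have $\nu_{gX,w}=\nu_{X,w}\circ g^{-1}$ for every mark $w$. Thus
$$
\delta_w(X,gX)=\nu_{X,w}(z)-\nu_{X,w}(u^{-1}z)=w(u),
$$
and 2 follows from (\ref{eq5}).
\end{proof}

\section{Twisted mutations}\label{SecMut}

Set $m=n-2$, and rename the variables $x_1,\ldots,x_n$ as $x,y,t_1,\ldots,t_m$. For a nonzero polynomial $P\in\C[t_1,\ldots,t_m]$, let
$$
H=\frac{x^2+y^2+P}{xy},\qquad K_P=\C(H,t_1,\ldots,t_m).
$$
Then $L$ is the function field of the nonsingular conic over $K_P$ with affine equation
\begin{equation}\label{eq6}
x^2-Hxy+y^2+P=0.
\end{equation}
Adjoin to $K_P$ a root $s$ of $s+s^{-1}=H$. We denote the involution $s\mapsto s^{-1}$ by a bar. Set
$$
z=x-sy,\qquad \overline z=x-s^{-1}y,
$$
so that (\ref{eq6}) becomes $z\overline z=-P$.

\begin{Lemma}\label{LemmaForm}
$K_P$ is twisted, with $K_P'=\C(s,t_1,\ldots,t_m)$. Equation (\ref{eq1}) holds for the above $z$, with
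$$
\eta=\pm\, d\log s\wedge d\log t_1\wedge\cdots\wedge d\log t_m.
$$
\end{Lemma}

\begin{proof}
We compute modulo $dt_1,\ldots,dt_m$. Differentiating (\ref{eq6}) and using $2x-Hy=z+\overline z$, we obtain
$$
(z+\overline z)\,dx\wedge dy\equiv xy\,dH\wedge dy.
$$
We have $dH=(s-s^{-1})\,d\log s$. From $(s-s^{-1})y=\overline z-z$ and $z\overline z=-P$ we have
$$
(s-s^{-1})\,dy\equiv-(z+\overline z)\,d\log z \pmod{ds}.
$$
Thus $d\log x\wedge d\log y\equiv-d\log s\wedge d\log z$. It follows that $\alpha$ is a multiple of $d\log z$ by an element of $K_P(s)$. Its poles are the two points at infinity of (\ref{eq6}). They are conjugate over $K_P$, since $H^2-4$ is not a square. We identify the residue field of the resulting closed point with $K_P(s)$ by means of the point $z=0$.
\end{proof}

Suppose that $f$ is a nonzero Laurent polynomial in $s,t_1,\ldots,t_m$. The $K_P'$-automorphism of $L'=K_P'(z)$ defined by
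$$
z\mapsto (f/\overline f)\,z
$$
takes $\overline z$ to $(\overline f/f)\,\overline z$. It therefore commutes with $\iota$, and restricts to an automorphism $g_{P,f}$ of $L$. By (\ref{eq1}), $g_{P,f}\in G$. Its inverse is $g_{P,\overline f}$.

The function $H$ is the well known conserved quantity of the Kronecker recursion, which appears in the next proof (cf.\ \cite{CZ}). Translations of the form $f/\overline f$ also occur in Teleman's construction of Coulomb branches \cite{T}.

\begin{Lemma}\label{LemmaPos}
Suppose that $P$ and $f$ have nonnegative real coefficients, and that the same monomials occur in $f$ and in $\overline f$. Then $g_{P,f}\in G_n^+$. If the coefficients are integers, then $g_{P,f}(S_{\Z})=S_{\Z}$.
\end{Lemma}

\begin{proof}
For $k\in\Z$, let
$$
y_k=\frac{s^{-k}\overline z-s^kz}{s-s^{-1}}\in L.
$$
Then $y_{-1}=x$, $y_0=y$, and
\begin{equation}\label{eq7}
y_{k+1}y_{k-1}=y_k^2+P,\qquad y_{k+r}+y_{k-r}=(s^r+s^{-r})\,y_k.
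\end{equation}
The first identity shows that $y_k\in S_{\R}$ for all $k$. Write $f=\sum_if_is^i$, where the $f_i$ are Laurent polynomials in $t_1,\ldots,t_m$. We have
\begin{equation}\label{eq8}
g_{P,f}(y_k)=\frac{s^{-k}\overline f^{\,2}\overline z-s^kf^2z}{(s-s^{-1})f\overline f}
=\frac1{f\overline f}\sum_{i,j}f_if_j\,y_{k+i+j},
\end{equation}
and by the second identity of (\ref{eq7}),
\begin{equation}\label{eq9}
f\overline f=\sum_if_i^2+\sum_{i>j}f_if_j\,\frac{y_{i-j}+y_{j-i}}{y_0}.
\end{equation}
These formulas contain no subtraction, and $g_{P,f}$ fixes the $t_i$. Thus $g_{P,f}(S_{\R})\subset S_{\R}$. The same is true of the inverse $g_{P,\overline f}$. If the coefficients are integers, the argument applies to $S_{\Z}$.

By (\ref{eq8}) and (\ref{eq9}), the tropicalization of $g_{P,f}$ depends on $f$ only through the set of monomials which occur in $f$. It is therefore unchanged if we replace $f$ with $f+\overline f$. But $g_{P,f+\overline f}$ is the identity.
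\end{proof}

We now choose $f$. Fix an integer $e\ge2$ with $2e>d$. Write $\zeta=(s,t_1,\ldots,t_m)$, and let $Y=(\mathbf P^1)^{m+1}$ be the corresponding compactification of the torus, with boundary $\partial Y$. Let
\begin{equation}\label{eq10}
f=\sum_{\mu\in\{-e,\ldots,e\}^{m+1}}c_\mu\zeta^\mu.
\end{equation}
For general coefficients, $\dv(f)=D-e\,\partial Y$, where $D$ is a nonsingular prime divisor of multidegree $(2e,\ldots,2e)$, by Bertini's theorem. Tuples of distinct prime numbers are Zariski dense in the space of coefficients. We can thus fix such an $f$ in which the $c_\mu$ are distinct prime numbers. Let $w_f=\ord_D$.

\begin{Lemma}\label{LemmaRigid}
Suppose that $\gamma$ is an automorphism of $\C(s,t_1,\ldots,t_m)$ which fixes $w_f$, and $\gamma(\eta)=\pm\eta$. Then $\gamma$ is the identity.
\end{Lemma}

\begin{proof}
$K_Y+D$ has multidegree $(2e-2,\ldots,2e-2)$, so it is very ample. By Lemma \ref{LemmaAdj}, $\gamma$ comes from an automorphism of $Y$. This automorphism preserves the polar divisor $\partial Y$ of $\eta$. Thus
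$$
\gamma(\zeta^\mu)=\lambda^\mu\zeta^{A\mu}
$$
for some $\lambda\in(\C^*)^{m+1}$ and some signed permutation matrix $A$.

The divisor of $f$ is preserved, so $\gamma(f)$ is a constant multiple of $f$. Comparing constant terms, we see that $\gamma(f)=f$. Hence $c_{A\mu}=\lambda^\mu c_\mu$ for all $\mu$. If $\mu$ is a standard basis vector, we apply this to $\mu$ and to $2\mu$, and obtain
$$
c_{2A\mu}\,c_\mu^2=c_{2\mu}\,c_{A\mu}^2.
$$
Since the coefficients are distinct primes, $A\mu=\mu$. Thus $A$ is the identity, and then $\lambda=1$.
\end{proof}

\begin{Lemma}\label{LemmaOne}
Suppose that $P\ne0$, and $f$ is as in (\ref{eq10}). Then $w_f$ is a mark of $K_P$. If $\mathcal W$ is the set of marks $w$ such that some element of $G$ takes $(K_P,w_f)$ to $(K_P,w)$, then
$$
\sum_{w\in \mathcal W}w(f/\overline f)=1.
$$
\end{Lemma}

\begin{proof}
By (\ref{eq2}) and Lemma \ref{LemmaRigid}, $w_f\circ\iota\ne w_f$. A nonsingular projective variety whose canonical bundle is $q$-very ample has covering gonality at least $q+2$ (Theorem 1.10 of \cite{BDELU}). The canonical bundle of $D$ is the $(2e-2)$-th power of a very ample bundle, so $D$ has covering gonality at least $2e>d$. Thus $w_f$ is a mark.

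By Lemma \ref{LemmaVis}, every mark is the valuation of a prime divisor on $Y$. We have $\dv(f/\overline f)=D-\iota(D)$. Hence the only marks which are nonzero on $f/\overline f$ are $w_f$, with value 1, and $w_f\circ\iota$.

It remains to show that $w_f\circ\iota\notin \mathcal W$. Suppose that $g\in G$ takes $(K_P,w_f)$ to $(K_P,w_f\circ\iota)$. Then $g'(\eta)=\eta$. Thus $\gamma=\iota\circ g'$ fixes $w_f$, and $\gamma(\eta)=-\eta$. This contradicts Lemma \ref{LemmaRigid}.
\end{proof}

\section{Existence of inequivalent twisted subfields}\label{SecEx}

Suppose that $L$ is the function field of a nonsingular conic over $K$, and let $(a,b)$ be the associated quaternion algebra. Its residue at a divisorial valuation $v$ of $K$ is the class $r_v$ of $a^{v(b)}b^{-v(a)}$ in $\kappa(v)^*/(\kappa(v)^*)^2$. This class depends only on the conic (cf.\ \cite{GS}). Let $\Sigma(K)$ be the set of isomorphism classes of those fields $\kappa(v)(\sqrt{r_v})$, with $r_v\ne1$, which are not uniruled. Then $\Sigma(g(K))=\Sigma(K)$ for every automorphism $g$ of $L$.

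\begin{Lemma}\label{LemmaFinite}
$\Sigma(K)$ is finite.
\end{Lemma}

\begin{proof}
Let $\tilde Y$ be a nonsingular projective model of $K(\sqrt a,\sqrt b)$. Suppose that $v$ contributes to $\Sigma(K)$, and let $\tilde v$ be a divisorial valuation of this field lying over $v$. Then $\kappa(\tilde v)$ is a finite extension of $\kappa(v)(\sqrt{r_v})$, so it is not uniruled. By Lemma \ref{LemmaVis}, $\tilde v$ is the valuation of a prime divisor on $\tilde Y$. Since $r_v\ne1$, this divisor is a zero or a pole of $a$ or of $b$. There are finitely many such divisors.
\end{proof}

\begin{Theorem}\label{TheoremMany}
The fields $K_P$, for nonzero $P$ with nonnegative real coefficients, lie in $2^{\aleph_0}$ distinct $G$-orbits. Those for which the coefficients are nonnegative integers lie in infinitely many distinct orbits.
\end{Theorem}

\begin{proof}
Fix $r\ge m+2$ so large that the space $U$ of polynomials of degree at most $2r$ in $t_1,\ldots,t_m$ has dimension greater than $(m+1)^2$. Identify $U$ with the space of forms of degree $2r$ on $\mathbf P^m$. The group $GL_{m+1}(\C)$ has no dense orbit on $U$. By Rosenlicht's theorem \cite{R}, there is a nonconstant invariant rational function $\varphi$ on $U$. Let $U^0$ be the open set of forms at which $\varphi$ is regular and which define a nonsingular hypersurface.

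For $P\in U^0$, let $V_P\rightarrow\mathbf P^m$ be the double cover branched along this hypersurface. The canonical map of $V_P$ is this cover, followed by the Veronese embedding of degree $r-m-1$. Hence $V_P$ is not uniruled, and its function field determines the branch locus up to projective equivalence. In particular, $\C(V_P)$ determines $\varphi(P)$.

The quaternion algebra of (\ref{eq6}) is $(H^2-4,-P)$. Its residue along $H=2$ is the class of $P$ in $\C(t_1,\ldots,t_m)$. Thus $\C(V_P)\in\Sigma(K_P)$. By Lemma \ref{LemmaFinite}, $\varphi$ takes only finitely many values on the set of $P\in U^0$ for which $K_P$ is in a given orbit.

The points of $U^0$ with positive integer coefficients are Zariski dense, so $\varphi$ takes infinitely many values on them. On a real segment joining two of these points with different values, $\varphi$ is a nonconstant rational function of one variable. All but finitely many points of the segment are in $U^0$, and $\varphi$ takes $2^{\aleph_0}$ values on them. Both conclusions follow.
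\end{proof}

\section{Free quotients}\label{SecFinal}

\noindent{\bf Proof of Theorem \ref{TheoremA}.}
Let $J$ be the set of $G$-orbits which contain a field $K_P$, where $P\ne 0$ has nonnegative real coefficients. For each $j\in J$ choose such a polynomial $P_j$, with integer coefficients whenever this is possible. By Theorem \ref{TheoremMany}, $J$ has cardinality $2^{\aleph_0}$, and infinitely many $P_j$ have integer coefficients.

Let $f$ be as in (\ref{eq10}), and let $\rho:G\rightarrow \mathcal F$ be the homomorphism which Theorem \ref{TheoremHom} associates to the pairs $(K_{P_j},w_f)$. It is trivial on mutations. Set $g_j=g_{P_j,f}$. By Lemma \ref{LemmaPos}, $g_j\in G_n^+$. By 2 of Theorem \ref{TheoremHom} and Lemma \ref{LemmaOne}, $\rho(g_j)$ is conjugate to $a_j$.

It follows that $\rho(G_n^+)$ and $\rho(G)$ both map onto the abelianization $\bigoplus_J\Z$ of $\mathcal F$. As subgroups of $\mathcal F$ they are free, and their rank must be $2^{\aleph_0}$. If $P_j$ has integer coefficients, then $g_j(S_{\Z})=S_{\Z}$ by Lemma \ref{LemmaPos}, and 3 follows in the same way. \qed

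\vskip .1truein
\noindent{\bf Proof of Corollaries \ref{CorB} and \ref{CorC}.}
The group $G_1$ consists of translations. By \cite{B}, $G_2$ is generated by translations, $SL_2(\Z)$ and $(x,y)\mapsto(y,(1+y)/x)$, which are all products of mutations. For $n\ge 3$, the kernel of $\rho$ contains the conjugates of mutations, and it contains the elements of finite order since free groups are torsion free. Corollary \ref{CorB} now follows from 2 of Theorem \ref{TheoremA}.

The group $GL_n(\Z)$ of monomial automorphisms normalizes $M_n$, acts on $\omega$ by the determinant, and $SL_n(\Z)\subset M_n$. Thus a product of mutations and monomial automorphisms which fixes $\omega$ is in $M_n$. Corollary \ref{CorC} follows from 3 of Theorem \ref{TheoremA}. \qed

\vskip .1truein
\noindent{\bf Proof of Corollary \ref{CorD}.}
Let $g=g_{P,f}$ be one of the $g_j$, so that $g$ is not a product of mutations and monomial automorphisms. Let $R$ be the ring of Laurent polynomials in $x,y,t_1,\ldots,t_m$. It suffices to find $W\in R$ such that $g(W)\in R$ and no automorphism of $L$ except the identity fixes $W$. For then $g$ is the only automorphism which takes $W_1=W$ to $W_2=g(W)$.

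We have $H\in R$, and $y_k\in R$ for all $k$ since $y_{k+1}+y_{k-1}=Hy_k$. The product $f\overline f$ is a polynomial in $H$ and the $t_i^{\pm1}$. By (\ref{eq8}), the elements
$$
t_1,\ \ldots,\ t_m,\quad H,\quad f\overline f\,x,\quad f\overline f\,y
$$
and their images under $g$ all lie in $R$. They generate the field $L$. Let $\mathcal L_k\subset L$ be the space of polynomials of degree at most $k$ in these elements.

Choose a nonsingular projective model $Z$ of $L$ and an effective divisor $\Delta$ on $Z$ such that $\mathcal L_1\subset H^0(Z,\Delta)$ has no base points. Then $\Delta$ is big, so we can fix $k\ge 1$ with $H^0(Z,K_Z+k\Delta)\ne0$. Let $q=\dim\mathcal L_k$, and let $\phi_1,\ldots,\phi_{q+1}$ be general elements of $\mathcal L_k$. By Bertini's theorem, the $D_i=\dv(\phi_i)+k\Delta$ are distinct nonsingular prime divisors which are not components of $\Delta$.

The spaces of forms $N_i=H^0(Z,K_Z+D_i)$ are nonzero. Since $Z$ is rational, the residue map embeds $N_i$ in $H^0(D_i,K_{D_i})$. Thus $D_i$ is not uniruled. Set
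$$
W=\prod_{i=1}^{q+1}\phi_i^{\,i}.
$$
Then $W$ and $g(W)$ are in $R$.

Suppose that $\gamma$ is an automorphism of $L$ which fixes $W$. By Lemma \ref{LemmaVis}, $\ord_{D_i}$ is the only divisorial valuation which is not uniruled and has value $i$ on $W$. Hence $\gamma$ fixes it, and $\gamma(N_i)=N_i$ by Lemma \ref{LemmaAdj}.

Let $\psi_i=\phi_i/\phi_1$. Then $\psi_iN_i=N_1$, and so also $\gamma(\psi_i)N_i=N_1$. Multiplication by $\gamma(\psi_i)/\psi_i$ thus preserves the nonzero finite dimensional space $N_i$, so this function is a constant $\epsilon_i$. Up to a scalar, the $\psi_i$ satisfy exactly one linear relation, and all of its coefficients are nonzero. Applying $\gamma$ to this relation, we see that all $\epsilon_i$ are equal to $\epsilon_1=1$. The $\psi_i$ generate $L$, so $\gamma$ is the identity. \qed

\end{document}
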